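\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Irr}{Irr}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}\smallskip}

\begin{document}
\title[The Fitting height conjecture]{The Fitting height conjecture for coprime actions and for good actions of nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20D10, 20D45, 20C15}
\keywords{solvable group, Fitting height, fixed point free action, good action, Weil module}

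\begin{abstract}
Let a finite group $A$ act on a finite solvable group $G$, and let $\ell(A)$ be the length of a longest chain of subgroups of $A$. Suppose that the action is coprime, or that $A$ is nilpotent and the action is good in the sense of Ercan, G\"ulo\u{g}lu and Jabara. We prove that the Fitting height of $G$ satisfies $h(G)\le \ell(A)+\ell(C_G(A))$. No assumption on regular orbits, wreath products or parity is needed. In particular this proves, for every finite group $A$, the conjecture that $h(G)\le\ell(A)$ for a coprime fixed point free action. For good actions the nilpotency of $A$ cannot be omitted.
\end{abstract}
\maketitle

\section{Introduction}

Suppose that a finite group $A$ acts by automorphisms on a finite solvable group $G$ of Fitting height $h(G)$. For $B\le A$ let $\ell(A:B)$ be the largest length of a chain of subgroups from $B$ to $A$, and put $\ell(A)=\ell(A:1)$. When $A$ is nilpotent, $\ell(A:B)$ counts the prime factors of $|A:B|$. Thompson's theorem \cite{Tho} on fixed point free automorphisms of prime order is the first case of the following problem.

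\medskip
\textbf{Conjecture.} \textit{If $C_G(A)=1$, and either $(|G|,|A|)=1$ or $A$ is nilpotent, then $h(G)\le\ell(A)$.}
\medskip

In the coprime case Berger \cite{Ber} proved this for nilpotent groups $A$ that are $C_q\wr C_q$-free for all primes $q$. Turull \cite{Tur86} proved that $h(G)\le\ell(A)+\ell(C_G(A))$ provided that every subgroup of $A$ acts with regular orbits on $G$, that is, has a regular orbit modulo the kernel on each irreducible invariant section. Further cases are treated in \cite{Esp,Tur97}; see also the survey \cite{Tur95}. For solvable $A$ one always has $h(G)\le2\ell(A)+h(C_G(A))$ by \cite{Tur84}. The coprime case of the conjecture is recorded as open in the recent paper \cite{GE}. Without coprimeness there is an exponential bound for nilpotent $A$ \cite{Dade}, and no bound for any other $A$ \cite{BH}.

Ercan, G\"ulo\u{g}lu and Jabara \cite{EGJ} call an action \emph{good} if $H=[H,B]C_H(B)$ whenever $B\le A$ and $H\le G$ is $B$-invariant. Coprime actions are good. Their main theorem gives $h(G)\le\ell(A:B)$ for a good fixed point free action and a subgroup $B$ with $\bigcap_{a\in A}[G,B]^a=1$. It requires that $A$ be nilpotent of odd order, be $C_q\wr C_q$-free for all $q$, and act with regular orbits. Under the same conditions on $A$, and for $G$ of odd order, the bound $\ell(A:B)+\ell(C_G(A))$ was obtained in \cite{EG21}. We remove all of these conditions except nilpotency, and in the coprime case we remove that as well.

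\medskip
\textbf{Theorem} (Theorem \ref{main}). \textit{Let $A$ act on the solvable group $G$. Suppose that $(|G|,|A|)=1$, or that $A$ is nilpotent and the action is good. Let $B\le A$ satisfy $\bigcap_{a\in A}[G,B]^a=1$. Then $A$ acts fixed point freely on at most $\ell(A:B)$ factors of the Fitting series of $G$. In particular}
\[h(G)\le\ell(A:B)+\ell(C_G(A)).\]

A group admitting a coprime or a nilpotent fixed point free group of automorphisms is solvable \cite{Row,BeH}. So the choice $B=1$ gives the following.

\medskip
\textbf{Corollary.} \textit{Let $A$ act on the finite group $G$ with $C_G(A)=1$. If the action is coprime, or if $A$ is nilpotent and the action is good, then $G$ is solvable and $h(G)\le\ell(A)$.}
\medskip

For every $A$ this bound is attained by a coprime action (see \cite{Gro} for solvable $A$, and \cite{Tur95}). Example \ref{ex} shows that it fails for a good action of $S_3$. We do not settle the conjecture for nilpotent groups whose action is not good.

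The proof uses Turull's towers \cite{Tur84} and shows that stabilizers of suitable characters shrink as one descends the tower. Regular orbits are replaced by the well known fact that a coprime module and its dual are permutation isomorphic. This alone disposes of the abelian layers. For a nonabelian layer we show that either the stabilizer shrinks by an extra step, or the action is so restricted that a Hall--Higman type argument applies. The character counts in Section 3 are in the tradition of \cite{HH,Shu}. The idea of locating, in the representation of an extraspecial group, linear characters of the preceding layer is Turull's \cite{Tur86}; see also \cite[Theorem 2.5]{EG23}.

All groups are finite. We write $H_\alpha$ for the stabilizer in $H$ of an object $\alpha$, $M^H$ for the fixed points of $H$ on a module $M$, and $M(\lambda)$ for the eigenspace of a linear character $\lambda$. Scalars are extended when eigenspaces are taken, and ordinary and modular characters are identified in coprime characteristic. Glauberman's lemma \cite[13.8]{Isa} gives a fixed point in any set on which a solvable group acts transitively, compatibly with a coprime operator group.

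\section{Good action and towers}

\begin{hypothesis}\label{hyp}
$A$ acts on the solvable group $G\ne1$, and either $(|G|,|A|)=1$, or $A$ is nilpotent and the action is good. We put $h=h(G)$.
\end{hypothesis}

Good action passes to invariant subgroups and quotients, and fixed points in a quotient are covered by fixed points \cite[Proposition 2.2]{EGJ}. Let $p$ divide $|G|$. Then every $H\le A$ is a direct product $H_p\times H_{p'}$ of a $p$-group and a $p'$-group, with $H_p=1$ in the coprime case. Moreover $A_p$ centralizes every $A$-invariant $p$-section $X$ of $G$, since $[X,A_p,A_p]=[X,A_p]$.

An \emph{$A$-tower} of height $h$ is a sequence of $A$-invariant $p_i$-subgroups $S_1,\dots,S_h$ such that $p_i\ne p_{i+1}$, $S_i$ normalizes $S_k$ for $i<k$, and the groups
\[P_h=S_h,\qquad P_i=S_i/C_{S_i}(P_{i+1})\quad(i<h)\]
are nontrivial. Under Hypothesis \ref{hyp} such a tower exists, by \cite[Lemma 1.9]{Tur84} and \cite[Proposition 2.6, Remark 2.8]{EGJ}. Fix one with $\prod|S_i|$ minimal, and put
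\[G_i=S_1\cdots S_i,\qquad V_i=P_i/\Phi(P_i),\qquad Z_i=Z(P_i).\]
Let $1=\mathbf F_0<\dots<\mathbf F_h=G$ be the Fitting series. The next lemma is essentially standard.

\begin{lemma}\label{tower}
\begin{itemize}
\item[(a)] $V_i$ is irreducible under $G_{i-1}A$. The group $P_i$ is elementary abelian or special, of exponent $p_i$ if $p_i$ is odd, and $P_1$ is abelian. For $i>1$ we have $C_{P_i}(S_{i-1})=\Phi(P_i)$ and $V_i^{Z_{i-1}}=0$.
\item[(b)] A quotient of $P_i$ with cyclic centre, in which $Z_i$ has nontrivial image, is of prime order or extraspecial.
\item[(c)] $A_{p_i}$ centralizes $G_i$.
\item[(d)] $P_i$ is $A$-isomorphic to a section of $\mathbf F_{h-i+1}/\mathbf F_{h-i}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By minimality $P_1$ is an irreducible $A$-module. Let $i>1$ and use induction. Suppose that a proper $G_{i-1}A$-invariant subgroup of $P_i$ is not centralized by $S_{i-1}$. Replacing $S_i$ by its preimage gives a smaller tower, because $[P_k,S_{k-1}]=P_k$ for $1<k<i$. So there is no such subgroup. Hence $[P_i,S_{i-1}]=P_i$, and every proper invariant subgroup lies in $C_{P_i}(S_{i-1})=P_i'=\Phi(P_i)$. This group is central by the three subgroups lemma. For odd $p_i$ the $p_i$-th power map is a homomorphism into it, and so is trivial on $[P_i,S_{i-1}]$. Finally $P_{i-1}$ is faithful on the irreducible module $V_i$.

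(b) Let $P_i$ be nonabelian and let $\kappa$ be maximal in $Z_i$. The fixed points of $S_{i-1}$ on $Z(P_i/\kappa)$ form the group $Z_i/\kappa$, which is therefore a direct factor. So $Z(P_i/\kappa)$ is elementary abelian, and (b) follows.

(c) $A_{p_i}$ centralizes $P_i$, and hence $P_{i-1},\dots,P_1$. Replacing $S_k$ by $C_{S_k}(A_{p_i})$ for $k\le i$ gives a tower again.

(d) If $X=S_i\cap\mathbf F_k$ has nontrivial image in $P_i$ and $i<h$, then $[S_{i+1},X]=[S_{i+1},X,X]$ covers $P_{i+1}$ and lies in $\mathbf F_{k-1}$. Starting from $S_1$, we see that $S_i\cap\mathbf F_{h-i+1}$ covers $P_i$. Also $S_i\cap\mathbf F_{h-i}$ has trivial image, since otherwise $\mathbf F_0$ would cover $P_h$.
\end{proof}

The following lemma is our substitute for regular orbits. It is a variant of \cite[13.24]{Isa}.

\begin{lemma}\label{cut}
Let $B=B_q\times B_{q'}$ act on a $q$-group $X$, with $B_q$ acting trivially, and let $XB$ act on a set containing a point $\alpha$. If $\lambda\in\Irr(X/\Phi(X))$ is trivial on $X_\alpha$, then $B_{\alpha x}\le B_\lambda$ for some $x\in X$.
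\end{lemma}

\begin{proof}
We may assume that $B$ stabilizes $\alpha X$. The $\Phi(X)$-orbits in $\alpha X$ form an affine space over $L=X/\Phi(X)X_\alpha$ in which $B_{q'}$ fixes a point. So they form a $B_{q'}$-set isomorphic to $L$. By Maschke's theorem every subgroup of $B_{q'}$ has equally many fixed points on $L$ and on $\Irr(L)$. These $B_{q'}$-sets are therefore isomorphic, and some $\Phi(X)$-orbit has stabilizer $(B_{q'})_\lambda$. Any point of that orbit will do, since $B_q$ fixes $\lambda$.
\end{proof}

\begin{example}\label{ex}
Let $V=\F_{11}^3$, and let $D\cong C_5\times C_5$ consist of the diagonal matrices of determinant $1$ and order dividing $5$. Let $c$ and $\tau$ be permutation matrices of orders $3$ and $2$. The group $A=\langle c,-\tau\rangle\cong S_3$ acts by conjugation on $G=V\rtimes D\langle c\rangle$. It has no nontrivial fixed points on $V$, $D$ or $\langle c\rangle$. Thus $C_G(A)=1$, while $h(G)=3>\ell(A)$.

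The action is good. Indeed, if $H\le G$ is $c$-invariant, then $c$ normalizes, and hence centralizes, a Sylow $3$-subgroup of $H$. It acts coprimely on $H\cap VD$, so $H=[H,c]C_H(c)$. The remaining cases follow from coprime action of an involution on $H$ or on $C_H(c)$.
\end{example}

\section{Hall--Higman type results}

Let $E$ be an extraspecial $p$-group and let $U=E/Z(E)$, a symplectic space over $\F_p$. Let $H$ be a $p'$-group acting on $E$ and centralizing $Z(E)$. A faithful irreducible $\C E$-module $W$ extends uniquely to $EH$ with determinant $1$ on $H$ \cite[8.16]{Isa}. We call this the \emph{Weil module}. Let $\omega$ be its character on $H$, and put $w=\omega(1)=|U|^{1/2}$. By uniqueness $\omega$ is rational valued, and an $H$-invariant central product decomposition of $E$ gives a tensor decomposition of $W$.

Let $R\le E$ with $R\cap Z(E)=1$, and put $\bar U=E/RZ(E)$. Induce the central character of $W$ from $R\times Z(E)$ to $E$. Frobenius reciprocity shows that the permutation module on $\bar U$ satisfies
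\begin{equation}\label{perm}
\C[\bar U]\cong\Hom(W^R,W)\quad\text{as $N_H(R)$-modules.}
\end{equation}
Taking $R=1$ gives $\omega(g)^2=|U^g|$. The image $\bar R$ of $R$ in $U$ is totally isotropic, and $\bar U$ has the factors $\bar R^\perp/\bar R$ and $\bar R^*$. So an element of $N_H(R)$ that centralizes $\bar U$ centralizes $U$.

\begin{lemma}\label{centre}
Let $z\in Z(H)$ have prime order $q$, with $U^z=0$, and put $e=\omega(z)=\pm1$. Let $K\le H$ be a $q'$-group. The eigenspaces $W(\xi)$ of the nontrivial characters $\xi$ of $\langle z\rangle$ all afford the same character $\phi$ of $K$. There is a linear character $\epsilon$ of $K$ with $\epsilon^2=1$ such that
\[\omega(zg)=e\epsilon(g)\quad(g\in K),\qquad \omega|_K=q\phi+e\epsilon.\]
Thus $\epsilon$ occurs in $\omega|_K$. An irreducible constituent of $\omega|_K$ can be missing from $\phi$ only if it is $\epsilon$ and has multiplicity one. If $q=2$, the larger eigenspace of $z$ contains all constituents.
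\end{lemma}

\begin{proof}
We have $\omega(zg)=\pm1$, and by Galois conjugation $\omega(z^kg)=\omega(zg)$ for $q\nmid k$. So the $W(\xi)$ afford the same character. The virtual character $W^z-W(\xi)$ is $g\mapsto\omega(zg)$, which has norm one.
\end{proof}

In the next two results $Q\trianglelefteq H$ is extraspecial of order $q^{2n+1}$, of exponent $q$ if $q$ is odd. Its centre is $\langle z\rangle$, and $U^z=0$. The letter $Y$ denotes a $\{p,q\}'$-group of automorphisms of $Q$ centralizing $z$; it need not act on $U$. Since the faithful irreducible characters of $Q$ have degree $q^n$, we have
\begin{equation}\label{size}
|U|=s^{q^n},\quad\text{where $s>1$ is a power of $p$ and }s\equiv1\pmod q.
\end{equation}
A noncentral element $g\in Q$ of order $q$ has $|U^g|=|U|^{1/q}$.

\begin{lemma}\label{linear}
If $Y\ne1$, then one of the following holds.
\begin{itemize}
\item[(a)] Every nontrivial linear character of $Q$ occurs in $W$, with multiplicity at least $2$ if $q$ is odd.
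\item[(b)] $q=2$, $|Y|$ is prime, and the linear characters of $Q$ that occur in $W$ generate $\Irr(Q/\langle z\rangle)$.
\end{itemize}
If $q=2$ and $Y$ is nonabelian, then $n\ge3$ and $\omega$ is positive on $Q$.
\end{lemma}

\begin{proof}
Let $\eta\ne1$ be linear. Suppose that $q$ is odd. Since $\omega(g)\equiv w\pmod q$, the character $\omega$ has a constant value $a$ on noncentral elements, and $|a|^q=w$. Hence
\[|Q|\dim W(\eta)=w+(q-1)e-qa\ge|a|^q-q|a|-(q-1).\]
As $\dim U$ is even, $s$ is a square, and so $|a|\ge(q-1)^{q^{n-1}}$. If $(q,n)=(3,1)$, then $Y\le SL_2(3)$ forces $p\ne2$, so $|a|\ge5$. In all cases the right side is at least $2q^{2n+1}$.

Let $q=2$. The determinant condition gives $\omega(g)\equiv w\pmod4$ for an involution $g$, and $2\omega(g)\equiv w+e\pmod8$ for $g$ of order $4$. So $\omega$ has constant values $a$ on noncentral involutions and $e'=\pm1$ on elements of order $4$. If $n=1$, then $Q\cong Q_8$, $|Y|=3$ and $p\ge5$, so $8\dim W(\eta)=w+e-2e'>0$.

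If $n\ge2$, then $w\equiv1\pmod8$. Thus $e=e'=1$, $a^2=w$ and $a\equiv1\pmod4$, and
\[|Q|\dim W(\eta)=(a-1)(a-1+\sigma),\qquad\sigma=\sum_{g^2=1}\eta(g)=\pm2^n.\]
Here $\eta$ corresponds to a vector of the quadratic space $Q/\langle z\rangle$, and singular and nonsingular vectors give opposite signs of $\sigma$. Since $|a|=s^{2^{n-2}}$, the product can vanish only if $s=p$ and $(n,p)$ is $(2,3)$, $(2,5)$ or $(3,3)$, and then only for one type of vector. In these cases $U$ is absolutely irreducible and symplectic, so $Q$ has minus type. Now $O_4^-(2)\cong S_5$ and $|O_6^-(2)|=2^7\cdot3^4\cdot5$, so $|Y|$ is prime. The vectors of either type span, which gives (b).

Finally, subgroups of odd order in $O^\pm_{2n}(2)$ are abelian for $n\le2$. For $n\ge3$ the number $|a|$ is an odd square, so $a>0$.
\end{proof}

Let $X\le Q$ normalize $R$, and let $\eta$ be a linear character of $Q$. We call $u\in\bar U$ \emph{admissible} if $u\ne0$ and $\eta$ is trivial on $X_u$.

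\begin{theorem}\label{HH}
Suppose that $Y$ is nonabelian and $\eta\ne1$.
\begin{itemize}
\item[(a)] $\bar U$ contains an admissible vector.
\item[(b)] Let $1\ne F\le H$ be a $q'$-group that acts faithfully on $Q$, fixes $z$ and $\eta$, and normalizes $X$ and $R$. Suppose that $F$ fixes a vector in each $X$-orbit of admissible vectors. Then $\dim W^R=1$, and $F$ acts on $W(\eta)$ by the linear character afforded by $W^R$.
\end{itemize}
\end{theorem}

\begin{proof}
By \eqref{perm}, the $\eta$-eigenspace of $X$ in $\C[\bar U]$ is $\mathcal E=\Hom_X(W^R\otimes\eta,W)$. It has a basis of twisted orbit sums, one for each orbit whose stabilizers lie in $\ker\eta$. Part (a) is clear if $\eta|_X=1$, and otherwise it amounts to $\mathcal E\ne0$. In (b), the group $F$ acts trivially on $\mathcal E$.

\emph{Case 1: $z$ centralizes $W^R$.} The stabilizer of $W^R$ in $E$ is $C_E(R)$, and it acts with kernel $R$. So $z$ normalizes $R$ and centralizes $C_E(R)/R$. As $U^z=0$, we get $C_E(R)=RZ(E)$ and $\dim W^R=1$. By \eqref{perm}, $\omega|_X$ is a permutation character times the character of $W^R$. The latter is trivial on $X$, because $\omega$ is rational, and is positive on $Q$ when $q=2$. Hence $\mathcal E\supseteq\Hom(W^R,W(\eta))$, which is nonzero by Lemma \ref{linear}. This gives (a) and (b).

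\emph{Case 2: $W^R$ has nonzero projection on $W(\xi)$ for some $1\ne\xi\in\Irr\langle z\rangle$.} Write $W(\xi)=\theta\otimes N$, where $\theta$ is the Weil module of $Q$. Since $\theta\otimes\eta\cong\theta$, the space $\Hom_X(W^R\otimes\eta,W(\xi))$ is nonzero. This proves (a).

In (b), this space is a faithful module for the simple algebra $\End_Q(W(\xi))=\End(N)$. So $F$ centralizes that algebra and acts on $N$ by scalars. We derive a contradiction. Let $b\in F$ have prime order $r$, and write $|[Q/\langle z\rangle,b]|=x^2$. Then $q\le x\le q^{n-1}$, as $b$ fixes $\eta$. The nontrivial powers of $b$ have traces $\pm q^n/x$ on $\theta$. Computing the trace of $b$ on $W(\xi)$ by Lemma \ref{centre} gives
\begin{equation}\label{trace}
w-1\le x\,(|\omega(b)|+1).
\end{equation}
Each eigenvalue of $b$ on a faithful irreducible $Q$-module has multiplicity at most $q^n(1+(r-1)/x)/r$. Therefore
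\[\dim[U,b]\ge(1-1/r)(1-1/x)\dim U.\]
The number $t=w/|\omega(b)|=|[U,b]|^{1/2}$ is a power of $p$, and by \eqref{size}
\[t\ge s^{\,q(x-1)(1-1/r)/2}.\]
For odd $q$ this gives $t\ge8^{(x-1)/2}\ge2x+1$. For $q=2$, either $r=3$ and $p\ge5$, or $r\ge5$ and $x\ge4$; again $t\ge2x+1$. Now \eqref{trace} yields $w\le2x+1$, whereas $w\ge s^{qx/2}\ge3^x>2x+1$.
\end{proof}

\begin{lemma}\label{orbits}
Let $Q\trianglelefteq H$ be as above, or of prime order $q$ with $U^Q=0$. Let $D\le H$ induce a $q'$-group on $Q$. If $D$ fixes a vector in every $Q$-orbit on $U$, then $D$ centralizes $U$.
\end{lemma}

\begin{proof}
$D$ acts trivially on $\C[U]^Q\cong\End_Q(W)$. This algebra contains $Z(Q)$ and the projections onto the spaces $W(\eta)$. So $D$ centralizes $Z(Q)$ and fixes every linear constituent of $W|_Q$. By Lemma \ref{linear} it centralizes $Q$, and hence it fixes all vectors.
\end{proof}

\begin{lemma}\label{frob}
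Let a $p'$-group $K$ act faithfully on an $\F_p$-space $M\ne0$. Suppose that the stabilizer of every nonzero vector is maximal and not normal in $K$. Then $|K|$ is odd, and $M$ is irreducible and not self-dual.
\end{lemma}

\begin{proof}
Suppose that $M=M_1\oplus M_2$ with nonzero submodules. Then $K_{u_1+u_2}=K_{u_1}\cap K_{u_2}$ forces $K_{u_1}=K_{u_2}$ for all nonzero $u_i\in M_i$, so this subgroup is normal. Thus $M$ is irreducible. An involution would send some $u\ne0$ to $-u$, and would normalize $K_u$ without lying in it. So $|K|$ is odd, and $K$ is solvable by \cite{FT}.

Let $N$ be a minimal normal subgroup and let $u\ne0$. Then $K=NK_u$, and $C_{K_u}(N)$ is normal in $K$, hence trivial. So $N$ is semiregular on nonzero vectors and has prime order $r$. Thus $K$ is a Frobenius group whose $r$ complements are the stabilizers. Put $t=|K_u|\ge3$ and $m=|M^{K_u}|$. Then $|M|=m^t$ by \cite[15.16]{Isa}. Counting nonzero vectors gives $r=(m^t-1)/(m-1)>|M|^{1/2}+1$. If $M$ were self-dual, it would have even dimension, because $r$ is odd and $M^N=0$. Then the prime $r$ would divide $|M|^{1/2}\pm1$, which is impossible.
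\end{proof}

\section{The Fitting height under good action}

Assume Hypothesis \ref{hyp} and keep the tower of Section 2. Put
\[d(H)=\ell(A:H)\quad(H\le A),\qquad f_i=|\{k\le i: C_{P_k}(A)=1\}|.\]
If $H<K$, then $d(H)\ge d(K)+1$, and equality implies that $H$ is maximal in $K$.

Let $1\ne\zeta\in\Irr(Z_i)$. If $P_i$ is nonabelian, choose an $S_{i-1}N_A(\ker\zeta)$-invariant complement $U_\zeta$ in $V_i$ to the radical of the form $\zeta([x,y])$. We make the same choice for all $\zeta$ with the same kernel. The preimage $E_\zeta$ of $U_\zeta$ in $P_i/\ker\zeta$ is extraspecial; let $W_\zeta$ be its Weil module over $\zeta$. If $P_i$ is abelian, put $U_\zeta=0$, $E_\zeta=P_i/\ker\zeta$ and $W_\zeta=\zeta$, with $A_\zeta$ acting trivially. In both cases put $K_\zeta=C_{A_\zeta}(U_\zeta)$.

\begin{definition}
The character $\zeta$ is \emph{deep} if $d(A_\zeta\cap A_\eta)>f_i$ for some $\eta\in\Irr(U_\zeta)$. It is \emph{tight} if
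\begin{itemize}
\item[(1)] $d(K_\zeta)\ge f_i$;
\item[(2)] $A_\zeta\cap A_\eta=K_\zeta$ for some $\eta\in\Irr(U_\zeta)$;
\item[(3)] every irreducible character of $A_\zeta/K_\zeta$ occurs in $W_\zeta$.
\end{itemize}
\end{definition}

Both properties depend only on $\ker\zeta$. Let $\zeta$ be tight and let $T\le A_\zeta$. Let $M$ be an $E_\zeta T$-module lying over $\zeta$, in characteristic zero or prime to the order of the acting group. Writing $M=W_\zeta\otimes N$ and using (3), we see that
\begin{equation}\label{tight}
M^T\text{ generates }M^{T\cap K_\zeta}\text{ as an $E_\zeta$-module.}
\end{equation}

The nonabelian layers are handled by the following proposition.

\begin{proposition}\label{key}
Let $P_j$ be nonabelian and let $1\ne\zeta\in\Irr(Z_j)$. Suppose that some character $\xi$ of $Z_{j-1}$ occurring in $U_\zeta$ is deep or tight.
\begin{itemize}
\item[(a)] The character $\zeta$ is deep or tight.
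\item[(b)] Suppose also that $j<h$, that $C_{P_{j+1}}(A)=1$, and that $A_{p_j}$ centralizes $V_{j+1}$. If $v\in V_{j+1}^*$ has nonzero $\zeta$-component, then $d(A_{vg})>f_j$ for some $g\in G_j$.
\end{itemize}
\end{proposition}

\begin{proof}
Write $p=p_j$, $q=p_{j-1}$, $f=f_j$, $S=S_{j-1}$ and $\Gamma=A_\zeta$, and drop the subscript $\zeta$ from $E$, $U$ and $W$. Put $Q=E_\xi$ and $Z(Q)=\langle z\rangle$. Let $\tilde Q$ and $\tilde Z$ be the preimages in $S$ of $Q$ and $Z_{j-1}$. Put $\Gamma_1=N_\Gamma(\ker\xi)$ and $T=\Gamma_\xi$.

The space $U$ is the orthogonal sum of the nonzero fixed spaces $U_1,\dots,U_t$ of maximal subgroups of $Z_{j-1}$, where $U_1=U^{\ker\xi}$. Put $U_0=U_2\perp\dots\perp U_t$. Let $E_i$ and $W_i$ be the corresponding subgroups and Weil modules, so that $W=W_1\otimes W_0$. We shall apply Section 3 to the action of $Q$ on $E_1$.

Let $\eta_0\in\Irr(U_\xi)$ witness that $\xi$ is deep or tight. Let $Y$ be the group induced by $T$ on $Q$; it is a $\{p,q\}'$-group by Lemma \ref{tower}(c). Define $\eta$ and $F$ as follows.
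\begin{itemize}
\item If $Y$ is abelian, put $\eta=1$ and $F=C_T(Q)$.
\item If $Y$ is nonabelian, we may assume that $\eta_0\ne1$. Put $\eta=\eta_0$ and $F=T_\eta$.
\end{itemize}
In both cases $T_q\le F\le A_\xi\cap A_{\eta_0}$. Since $f\le f_{j-1}+1$, one of the following holds:
\begin{itemize}
\item[(D)] $d(F)\ge f$;
\item[(T)] $d(F)=f-1$, $\xi$ is tight, $F=K_\xi$ and $C_{P_j}(A)=1$.
\end{itemize}
In case (T) we have $U_1^F=0$. Indeed, $V_j^A=0$ implies $V_j(\xi')^{A_\xi}=0$ whenever $\ker\xi'=\ker\xi$, and \eqref{tight} applies. The proof now falls into five steps.

\step{(1) Let $S\Gamma$ act on a set containing a point $\alpha$. If the image of $\tilde Q_\alpha$ in $Q$ lies in $\ker\eta$ and does not contain $z$, then $\Gamma_{\alpha y}\le F$ for some $y\in\tilde Q$.}

Let $\Delta$ be the set of $\tilde Z$-orbits in $\alpha\tilde Q$. We claim that $T_\delta\le F$ for some $\delta\in\Delta$. If $Y$ is nonabelian, this is Lemma \ref{cut}.

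Let $Y$ be abelian, and let $B$ be the stabilizer of $\Delta$ in $T$. The image $I$ of $\tilde Q_\alpha$ in $U_\xi$ is totally isotropic and $B$-invariant. So the abelian $q'$-group $B/C_B(Q)$ is faithful on $U_\xi/I$ and has a regular orbit on its characters. Lemma \ref{cut}, applied to a character in this orbit, proves the claim.

Finally, Lemma \ref{cut} applied to $\tilde Z$ and $\xi$ gives a point of $\delta$ whose stabilizer in $\Gamma$ lies in $T$, and hence in $T_\delta$.

\step{(2) Let $R\le E_1$ meet $Z(E)$ trivially, and put $\bar U=E_1/RZ(E)$. Let $X\le Q$ and $F^\circ\le F$ normalize $R$, and let $F^\circ$ normalize $X$. Suppose that every $X$-orbit of admissible vectors of $\bar U$ contains some $u$ with $d(F^\circ_u)\le f$. Then one of the following holds.
\begin{itemize}
\item[(i)] The group $D=C_F(U_1)$ lies in $F^\circ$, and $d(D)=f$.
\item[(ii)] {\rm(D)} holds, $Y$ is nonabelian, and $F$ acts on $W_1(\eta)$ and on $W_1^R$ by the same linear character.
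\item[(iii)] {\rm(T)} holds, and every irreducible $F$-constituent of $W_1$ occurs in $W_1(\xi)$.
\end{itemize}
In {\rm(ii)} and {\rm(iii)} moreover $F^\circ=F$ and $F_q$ centralizes $U_1$; there we put $D=F$. If $R=1$ and $X=Q$, then {\rm(i)} holds.}

Admissible vectors exist, by Theorem \ref{HH}(a) or because $\eta=1$. Suppose that $K\le F^\circ$ centralizes $Q$ and fixes an admissible vector $u$. The decomposition $\bar U=\bar U^K\oplus[\bar U,K]$ is $X$-invariant, so
\begin{equation}\label{add}
u+u'\text{ is admissible for all }u'\in[\bar U,K].
\end{equation}
In particular, if $K$ fixes all admissible vectors, then it centralizes $\bar U$ and $U_1$.

In case (D) we have $F^\circ=F$ and $d(F)=f$, and $F$ fixes a vector in each admissible orbit. Hence $C_F(Q)$, which contains $F_q$, centralizes $U_1$. If $F=C_F(Q)$, we have (i). Otherwise Theorem \ref{HH}(b) gives (ii), with $\dim W_1^R=1$ and so $R\ne1$.

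In case (T) the group $F$ centralizes $Q$ and $\bar U^F=0$. So for every admissible $u$ the subgroup $F^\circ_u$ is maximal in $F$, and $d(F^\circ_u)=f$. Suppose that some $K=F^\circ_u$ is normal in $F^\circ$. For $u'\in[\bar U,K]$ we have $F^\circ_{u+u'}\le K$, with equality by \eqref{add}. Thus $[\bar U,K]=0$ and (i) holds.

We may therefore assume that $F^\circ=F$ and that all admissible vectors have maximal nonnormal stabilizers. Such stabilizers contain the direct factor $F_q$, so $F_q$ centralizes $U_1$.

This situation is impossible if $R=1$ and $X=Q$. Each irreducible $\F_pQ$-constituent $\theta$ of $U_1$ contains an admissible vector $e_\theta$. For $\eta\ne1$ this follows from Theorem \ref{HH}(a), applied to the Heisenberg group of $\theta\oplus\theta^*$. Consider the $F$-module
\[\bigoplus_\theta\{\varphi(e_\theta):\varphi\in\Hom_Q(\theta,U_1)\}\subseteq U_1,\]
the sum being over isomorphism types. Its nonzero vectors are admissible. Its $Q$-translates span $U_1$, so it has the same irreducible constituents as the self-dual module $U_1$. This contradicts Lemma \ref{frob}.

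For (iii) it suffices, by Lemma \ref{centre}, to show that the character $\epsilon$ of $F$ occurs at least twice in $W_1$. If $Y$ is abelian, Lemma \ref{frob} applies to $\bar U$. The self-dual submodule $\bar R^\perp/\bar R$ is then zero, and $F$ acts on $U_1$ as a group of odd order. By \eqref{perm} and rationality, $W_1\cong\C[\bar U]$ as $F$-modules. So $\epsilon=1$ occurs at least twice.

If $Y$ is nonabelian, $Q$ has a noncentral element $g$ of order $q$. Then $U_1$ is the orthogonal sum of the $q$ fixed spaces of the elements $gz^k$, and $Q$ permutes these spaces transitively. So $F$ has character $\chi^q$ on $W_1$, where $\chi$ is the Weil character of one summand. Also $\epsilon=\epsilon_0^q$, where $\epsilon_0$ is attached to $\chi$ by Lemma \ref{centre}. Now $\chi$ contains $\epsilon_0$, and the permutation character $\chi^2$ contains the trivial character at least twice. Hence $\chi^q$ contains $\epsilon_0^{q-2}=\epsilon$ at least twice.

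\step{(3) There is a nonzero $S\Gamma_1$-submodule $J$ of $W_0$, independent of $R$, $X$ and $F^\circ$, with the following property. In the situation of {\rm(2)}, if $N$ is a $\C\Gamma$-module with $(W\otimes N)^\Gamma=0$, then $(W_1^R\otimes J\otimes N)^D=0$.}

We choose two distinct nonzero eigenspaces $W_1^a$ and $W_1^b$ of $z$ on $W_1$. If $q=2$, let $W_1^a$ be the larger and $W_1^b$ the smaller one. If $q$ is odd, take $W_1^a=W_1(\xi)$ and $W_1^b=W_1^z$, unless $W_1^z=0$. In that exceptional case $\dim W_1=q-1$, so $p=2$ and $q-1$ is a power of $2$. Then $\Gamma_1=T$, as $A_2$ centralizes $S$, and we take $W_1^b=W_1(\xi^{-1})$.

In all cases $W_1^b$ is $S\Gamma_1$-invariant, and the stabilizer of $W_1^a$ in $\Gamma_1$ is $T$. For $i\ge2$ let $J_i\le W_i$ be the $\Gamma$-translate of $W_1^b$ if $U_i$ is $\Gamma$-conjugate to $U_1$, and let $J_i=W_i$ otherwise. Put $J=J_2\otimes\dots\otimes J_t$ and $N_1=J\otimes N$. The subspace $W_1^a\otimes J$ has stabilizer $T$ in $\Gamma$, and the sum of its distinct translates is direct. So for every $\Gamma^*\le\Gamma$,
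\begin{equation}\label{piece}
(W\otimes N)^{\Gamma^*}=0\quad\Longrightarrow\quad(W_1^a\otimes N_1)^{T\cap\Gamma^*}=0.
\end{equation}

Suppose first that $T_q=F_q$ centralizes $U_1$. By Lemma \ref{centre} and \eqref{piece},
\begin{equation}\label{mu}
(\mu\otimes N_1)^T=0
\end{equation}
for every irreducible $T$-constituent $\mu$ of $W_1(\xi)$. The same holds for every constituent of $W_1$ if $q=2$, and for every repeated constituent of $W_1$ if $q$ is odd.

Assume (D), so that $D=F$. If $Y=1$, then $T=F$ acts trivially on $W_1$, and \eqref{mu} gives $N_1^D=0$. Otherwise Lemma \ref{linear} provides a linear character $\eta'$ of $Q$ with $T_{\eta'}=F$ that occurs in $W_1$, at least twice if $q$ is odd. Namely, we take $\eta'=\eta$ if $Y$ is nonabelian, and $\eta'$ in a regular $Y$-orbit if $Y$ is abelian. In both (i) and (ii), $F$ acts on $W_1(\eta')$ and on $W_1^R$ by one linear character $\lambda$. Since $W_1$ contains the module induced from $W_1(\eta')$ to $T$, \eqref{mu} applies to every constituent of $\operatorname{Ind}_F^T\lambda$. Hence $(\lambda\otimes N_1)^F=0$, as required.

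Assume (T). Then \eqref{mu} and \eqref{tight} give $(W_1(\xi)\otimes N_1)^F=0$, which settles (iii). In (i) the group $F/D$ has prime order different from $q$ and acts fixed point freely on $U_1$. An element $g\in F\setminus D$ has trace $(\omega(g)-\omega(zg))/q$ on $W_1(\xi)$, where $\omega$ is the character of $W_1$ and both values are $\pm1$. This trace is an integer divisible by $\dim W_\xi$, since $g$ centralizes $Q$. So it is zero unless $|Q|=2$. If $|Q|=2$, the trace vanishes on one of the two eigenspaces of $z$; moreover $T=F$, so $(W_1\otimes N_1)^F=0$ by \eqref{mu}. In either case the regular module of $F/D$, tensored with $N_1$, has no nonzero $F$-fixed vector. Thus $N_1^D=0$.

It remains to treat the case where (T) and (i) hold and $|F:D|=q$. This does not occur for coprime actions. Here $A_q\le F$, and $F_{q'}$ centralizes $U_1$. Put $\Gamma^*=D_q\times\Gamma_{q'}$, a normal subgroup of index $q$ in $\Gamma$. It suffices to show that $(W\otimes N)^{\Gamma^*}=0$. For then \eqref{piece}, Lemma \ref{centre} and \eqref{tight} give $(W_1(\xi)\otimes N_1)^D=0$, and so $N_1^D=0$.

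By \eqref{tight}, some vector of $V_j(\xi)$ fixed by $(A_\xi)_{q'}$ has nonzero projection on $U_1$. Summing its translates, we see that $V_j^{A_{q'}}$ has nonzero projection on $U_1$. The image of $V_j^{A_{q'}}$ in $U$ is totally isotropic, because $C_{P_j}(A)=1$ and $A_q\le\Gamma$ give
\[C_{P_j}(A_{q'})'\le C_{Z_j}(A_{q'})=[C_{Z_j}(A_{q'}),A_q]\le\ker\zeta.\]
In this image choose an irreducible $A_q$-submodule $L$ with nonzero projection on $U_1$. Then $\Gamma^*$ centralizes $L$, and $\Gamma/\Gamma^*$ acts fixed point freely on it. The preimage of $L$ in $E$ is abelian and splits $\Gamma$-invariantly as $Z(E)\times L$. As $U^{\Gamma^*}$ is nondegenerate, $C_E(\Gamma^*)$ permutes the characters of $L$ occurring in $W$ transitively. So if $(W\otimes N)^{\Gamma^*}\ne0$, it contains an eigenvector for a nontrivial character of $L$. The sum of its $q$ translates is a nonzero $\Gamma$-fixed vector, a contradiction.

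\step{(4) Part {\rm(a)} holds.}

Suppose that $\zeta$ is not deep. As $U$ and $\Irr(U)$ are isomorphic $\Gamma$-sets, $d(\Gamma_u)\le f$ for all $u\in U$. By (1), step (2) applies with $R=1$, $X=Q$ and $F^\circ=F$. So (i) holds, and every nonzero vector of $U_1$ has stabilizer $D$ in $F$.

Let $u\in U_1$ be admissible and let $u_0\in U_0$. By (1), some $\tilde Q$-conjugate of $u+u_0$ has its $\Gamma$-stabilizer inside $F$, and hence inside $D$. As $d(D)=f$, this stabilizer equals $D$. Thus $D$ is the stabilizer of a vector of $U$, and it fixes a vector in every $S$-orbit on $U_0$.

Decompose $U_0$ orthogonally according to the kernels of its irreducible $S$-constituents. Each summand contains a nonzero $D$-fixed vector and so is $D$-invariant. Lemmas \ref{tower}(b) and \ref{orbits} show that $D$ centralizes each summand. Hence $D=K_\zeta$, and the first two conditions for tightness hold. If $N$ is an irreducible $\Gamma/D$-module, then $D$ acts trivially on $W_1\otimes J\otimes N$. So $(W\otimes N)^\Gamma\ne0$ by (3), and $\zeta$ is tight.

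\step{(5) Part {\rm(b)} holds.}

Suppose not. Let $M=V_{j+1}^*(\zeta)$, and let $m\ne0$ be the $\zeta$-component of $v$. Then $M^\Gamma=0$. By Lemma \ref{cut}, every conjugate of $v$ under $S_jS$ has a $Z_j$-conjugate whose stabilizer lies in $\Gamma$, and therefore fixes its $\zeta$-component. Hence $d(\Gamma_{m'})\le f$ for all $m'\in mES$.

Write $M=\bar W\otimes\bar N$, where a bar on a complex module denotes reduction modulo $p_{j+1}$ and $\bar N$ is an $S\Gamma$-module. As $\Gamma$ acts on $M$ as a $p_{j+1}'$-group, $\bar N|_\Gamma$ lifts to a complex module $N$ with $(W\otimes N)^\Gamma=0$. Project an $E_0S\Gamma_1$-invariant lattice of $W_0$ to the direct summand $J$ and reduce. This gives an $E_1S\Gamma_1$-epimorphism
\[\pi:M\longrightarrow\bar W_1\otimes\bar J\otimes\bar N,\]
also when $p_{j+1}=q$. Since $E_0$ is irreducible on $\bar W_0$, we may replace $m$ by an $E_0$-conjugate and assume that $\pi(m)\ne0$. Then $\pi$ vanishes nowhere on $\Omega=mE_1\tilde Q$.

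The group $\tilde Q$ permutes the $E_1$-orbits in $\Omega$ transitively. By Glauberman's lemma one of them, say $\mathcal O$, is invariant under the $q'$-part of the stabilizer of $\Omega$ in $F$. Let $\tilde X$ and $F^\circ$ be the stabilizers of $\mathcal O$ in $\tilde Q$ and in $F$. As $F_q$ commutes with $\tilde Q$, we have $F_{m'}\le F^\circ$ for all $m'\in\Omega$. Since $A_p$ acts trivially on $M$, Glauberman's lemma lets us assume that $m\in\mathcal O$ is fixed by $\tilde XF^\circ$. Put $R=(E_1)_m$, and let $X$ be the image of $\tilde X$ in $Q$. The $Z(E)$-orbits in $\mathcal O$ are then identified with $\bar U=E_1/RZ(E)$.

Let $m'\in\mathcal O$ lie over an admissible vector. By (1) there is $y\in\tilde Q$ with $B=\Gamma_{m'y}\le F$. So $B\le F^\circ$ and $d(B)\le f$. The group $B$ stabilizes $m'\tilde Q\cap\mathcal O=m'\tilde X$. Here $B_q$ fixes every point, and $B_{q'}$ fixes some point by Glauberman's lemma. Thus the hypothesis of (2) holds. But $\pi(m)$ is a nonzero vector of $\bar W_1^R\otimes\bar J\otimes\bar N$ fixed by $F^\circ$, and $D\le F^\circ$. This contradicts (3).
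\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Assume Hypothesis \ref{hyp}, and let $B\le A$ satisfy $\bigcap_{a\in A}[G,B]^a=1$. Then $A$ acts fixed point freely on at most $\ell(A:B)$ of the factors $\mathbf F_i/\mathbf F_{i-1}$. In particular
\[h(G)\le\ell(A:B)+\ell(C_G(A)).\]
\end{theorem}

\begin{proof}
We prove the following two statements together by induction on $j$.
\begin{itemize}
\item[(I$_j$)] Every nontrivial $\psi\in\Irr(V_j)$ has a $G_j$-conjugate $\psi'$ with $d(A_{\psi'})\ge f_j$.
\item[(II$_j$)] Every nontrivial $\zeta\in\Irr(Z_j)$ has a $G_j$-conjugate that is deep or tight.
\end{itemize}
Statement (I$_1$) is clear. If $P_j$ is abelian, then (II$_j$) follows from (I$_j$). Otherwise $j>1$, and (II$_j$) follows from (II$_{j-1}$) and Proposition \ref{key}(a).

To prove (I$_{j+1}$), identify $\Irr(V_{j+1})$ with $V=V_{j+1}^*$, and let $0\ne v\in V$. The stabilizer of $v$ in $P_j$ is proper, so some nontrivial $\psi\in\Irr(V_j)$ is trivial on it. If $P_j$ is abelian, we choose $\psi$ so that $v$ has nonzero $\psi$-component. By (I$_j$) and Lemma \ref{cut} we may conjugate and assume that
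\[A_v\le A_\psi,\qquad d(A_\psi)\ge f_j.\]
This suffices if $f_{j+1}=f_j$. So let $C_{P_{j+1}}(A)=1$, whence $V^A=0$.

If $P_j$ is abelian, then $V(\psi)^{A_\psi}=0$. As $A_v$ fixes the $\psi$-component of $v$, we get $A_v<A_\psi$. If $A_{p_j}$ acts nontrivially on $V$, then it fixes no nonzero vector, by Lemma \ref{tower}(a) and (c). Since $A_{p_j}\le A_\psi$, again $A_v<A_\psi$. In both cases $d(A_v)\ge f_j+1$.

In the remaining case choose $\zeta\in\Irr(Z_j)$ such that $v$ has nonzero $\zeta$-component, and choose $\xi\in\Irr(Z_{j-1})$ occurring in $U_\zeta$. Both are nontrivial by Lemma \ref{tower}(a). By (II$_{j-1}$) we may conjugate $v$, $\zeta$ and $\xi$ simultaneously so that $\xi$ is deep or tight. Proposition \ref{key}(b) now completes the induction.

By the hypothesis on $B$, the subgroup $N=S_h\cap[G,B]$ is proper in $S_h$. It is normalized by $G_h$ and contains $[S_h,B]$. Choose a nontrivial $\psi\in\Irr(V_h)$ that is trivial on $N$. Then $B$ fixes every $G_h$-conjugate of $\psi$, and (I$_h$) gives
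\[f_h\le\ell(A:B).\]
If $A$ acts fixed point freely on $\mathbf F_{h-i+1}/\mathbf F_{h-i}$, then $C_{P_i}(A)=1$ by Lemma \ref{tower}(d) and good action. This proves the first assertion. In each of the other factors the fixed points are nontrivial and are covered by $C_G(A)$. So there are at most $\ell(C_G(A))$ such factors.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BH} S. D. Bell, B. Hartley, A note on fixed-point-free actions of finite groups, Quart. J. Math. Oxford (2) 41 (1990), 127--130.
\bibitem{BeH} V. V. Belyaev, B. Hartley, Centralizers of finite nilpotent subgroups in locally finite groups, Algebra and Logic 35 (1996), 217--228.
\bibitem{Ber} T. R. Berger, Nilpotent fixed point free automorphism groups of solvable groups, Math. Z. 131 (1973), 305--312.
\bibitem{Dade} E. C. Dade, Carter subgroups and Fitting heights of finite solvable groups, Illinois J. Math. 13 (1969), 449--514.
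\bibitem{EG21} G. Ercan, \.I. \c{S}. G\"ulo\u{g}lu, Good action of a nilpotent group with regular orbits, arXiv:2112.04407.
\bibitem{EG23} G. Ercan, \.I. \c{S}. G\"ulo\u{g}lu, Noncoprime action of a cyclic group, arXiv:2307.01627.
\bibitem{EGJ} G. Ercan, \.I. \c{S}. G\"ulo\u{g}lu, E. Jabara, Good action on a finite group, arXiv:1911.06588.
\bibitem{Esp} A. Espuelas, On the Fitting length conjecture, Arch. Math. 53 (1989), 524--527.
\bibitem{FT} W. Feit, J. G. Thompson, Solvability of groups of odd order, Pacific J. Math. 13 (1963), 775--1029.
\bibitem{Gro} F. Gross, A note on fixed-point-free solvable operator groups, Proc. Amer. Math. Soc. 19 (1968), 1363--1365.
\bibitem{GE} \.I. \c{S}. G\"ulo\u{g}lu, G. Ercan, Fixing size and Fitting height, arXiv:2606.07242.
\bibitem{HH} P. Hall, G. Higman, On the $p$-length of $p$-soluble groups and reduction theorems for Burnside's problem, Proc. London Math. Soc. (3) 6 (1956), 1--42.
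\bibitem{Isa} I. M. Isaacs, Character Theory of Finite Groups, Dover, New York, 1994.
\bibitem{Row} P. Rowley, Finite groups admitting a fixed-point-free automorphism group, J. Algebra 174 (1995), 724--727.
\bibitem{Shu} E. Shult, On groups admitting fixed point free abelian operator groups, Illinois J. Math. 9 (1965), 701--720.
\bibitem{Tho} J. G. Thompson, Finite groups with fixed-point-free automorphisms of prime order, Proc. Nat. Acad. Sci. U.S.A. 45 (1959), 578--581.
\bibitem{Tur84} A. Turull, Fitting height of groups and of fixed points, J. Algebra 86 (1984), 555--566.
\bibitem{Tur86} A. Turull, Fixed point free action with regular orbits, J. Reine Angew. Math. 371 (1986), 67--91.
\bibitem{Tur95} A. Turull, Character theory and length problems, in: Finite and Locally Finite Groups (Istanbul, 1994), Kluwer, Dordrecht, 1995, 377--400.
\bibitem{Tur97} A. Turull, Cyclic by prime fixed point free action, Proc. Amer. Math. Soc. 125 (1997), 3465--3470.
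\end{thebibliography}
\end{document}
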